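\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pb}{\overline{\mathbb P}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\FPS}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\Cl}{\mathcal C}
\newcommand{\mesh}{\mathfrak a}
\newcommand{\hh}{\mathfrak h}
\newcommand{\im}{\mathsf i}
\newcommand{\Arm}{\mathsf{Arm}}
\newcommand{\Pass}{\mathsf{Pass}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
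\renewcommand{\Im}{\operatorname{Im}}

\title{From the Airy line ensemble to CLE$_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the scaling limit of level sets of the centered, unsmoothed height function of the Airy line ensemble. Its large excursions above $1/\sqrt8$ and below $-1/\sqrt8$ trace out the sign clusters of the Gaussian free field, which are the clusters of a critical Brownian loop soup. Their outer contours yield the conformal loop ensemble CLE$_4$, and crossing events have a conformally invariant limit. The main tool is a universality theorem for level-set percolation of the free field under unbounded, non-Gaussian perturbations.
\end{abstract}
\maketitle

\section{Introduction and main results}

The Airy line ensemble $\mathcal A=\{\mathcal A_i\}_{i\ge1}$ \cite{PS,CH} is the stationary family of ordered random curves seen at the edge of Dyson Brownian motion, of random tilings, and of solvable growth models. Its height function is
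\[
h(t,x)=\#\{i\ge1:\mathcal A_i(t)\ge x\}.
\]
Dimitrov, Fu and Zhou \cite{DFZ} showed that the fluctuations of $h$ converge to the Gaussian free field (GFF) in the coordinate $t+\im\sqrt{-x}$. Gorin and Zhang \cite{GZ} extended this to the Airy$_\beta$ line ensembles. The ensemble therefore has a hidden conformal symmetry.

These theorems see the symmetry only through averages against test functions. One would like to know whether it is present in the geometry of the curves themselves. Contour loops of rough surfaces are expected to be universal \cite{KH}, and those of the GFF are variants of SLE$_4$ \cite{SS}. Convergence of averages gives no information on this question. Whether two pieces of a level set connect is decided at the scale of neighboring curves, where the height function is far from Gaussian. In this paper we show that the contours of the Airy height function nevertheless converge to those of the GFF.

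\medskip

For $T>0$ and $z=t+\im y$ in the upper half-plane $\HH$, put
\[
H_T(z)=h(T^{1/2}t,-Ty^2)-\E[h(T^{1/2}t,-Ty^2)].
\]
This function jumps by one across each curve. Filling in the jumps with vertical walls turns its graph into a continuous surface. A \emph{positive island} is a connected component of the part of the surface above height $1/\sqrt8$. A \emph{negative island} is a component of the part below $-1/\sqrt8$. The \emph{shore} of an island is its outer boundary in the surface. We identify these sets with their projections to $\HH$. A shore is then made of pieces of the rescaled curves $\mathcal A_i$ and of horizontal segments at deterministic heights.

Let $\Phi$ be the GFF on $\HH$, with covariance $-\frac1{2\pi}\log|\frac{z-w}{z-\bar w}|$. It determines a collection of disjoint compact sets, its positive and negative \emph{clusters} \cite{ALS3}. They have the law of the closed clusters of the critical Brownian loop soup, with independent fair signs. The outer boundaries of the outermost clusters form a CLE$_4$ \cite{SW}.

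For a topological embedding $\Theta$ of $[-3,3]^2$ in the plane, write
\[
\Theta_h=\Theta([-3,3]\times[-1,1]),\qquad \Theta_v=\Theta([-1,1]\times[-3,3]),\qquad \Theta_\square=\Theta([-2,2]^2).
\]
A set \emph{crosses} one of these rectangles horizontally if it contains a continuum in the rectangle that joins its left and right sides. Vertical crossings are defined in the same way.

\begin{theorem}\label{Thm.Main}
There are couplings of $H_T$ with $\Phi$ such that $\ang{\sqrt\pi H_T-\Phi,\varphi}\to0$ in probability for every $\varphi\in C_c^\infty(\HH)$, and such that the following hold. For every compact $\K\subset\HH$, every $\e>0$ and every embedding $\Theta$ into $\HH$, with probability tending to one as $T\to\infty$:
\begin{enumerate}
\item[(a)] Every island of diameter at least $\e$ that meets $\K$ lies in the $\e$-neighborhood of a cluster of the same sign.
\item[(b)] Every cluster of diameter at least $\e$ that meets $\K$ is within Hausdorff distance $\e$ of an island of the same sign. If the cluster is outermost, its CLE$_4$ loop is within Hausdorff distance $\e$ of the shore of this island.
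\item[(c)] If an island crosses $\Theta_h$ horizontally, then a cluster of the same sign crosses $\Theta_\square$ horizontally. The same is true with islands and clusters exchanged.
\end{enumerate}
\end{theorem}

\begin{remark}
The rectangles $\Theta_h$ and $\Theta_\square$ can be arbitrarily close, so (c) is convergence of crossing events in the sense of \cite{SSm}, to a conformally invariant limit. The height $1/\sqrt8$ equals $\lambda/\sqrt\pi$, where $2\lambda=\sqrt{\pi/2}$ is the height gap of the GFF.
\end{remark}

\begin{remark}
The theorem does not exclude additional islands that run along a limiting cluster. It says nothing about islands that stay within $o(1)$ of the real axis. Shores are shown to converge as sets, and we do not claim convergence as parametrized curves.
\end{remark}

The proof has two parts. In Proposition~\ref{Prop.Decomp} we use Dyson Brownian motion to write the surface as a smoothed GFF plus an independent noise, up to a uniformly small error. The noise is non-Gaussian and unbounded, but it has short range and a reflection symmetry. Proposition~\ref{Prop.Compare} then shows that no such noise affects macroscopic level sets. More precisely, a path on which the perturbed field exceeds $u$ is shadowed by a path on which the metric graph GFF exceeds $u-\lambda$. A failure of shadowing can be followed down through the scales, and at most scales it forces a four-arm event. The four-arm exponent is $2$, which exactly balances the entropy of the location. The symmetry of the noise strictly increases the exponent, and this rules the failure out.

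Contour lines are known to converge for the discrete GFF \cite{SS} and for gradient fields with even, uniformly convex potential \cite{Mil}. Related results hold for the metric graph GFF \cite{Lupu,ALS2,ALS3}, for double dimers \cite{Ken,Dub}, and for the four-state Potts model \cite{ADHLM}. Those models have an exact symmetry that reverses heights and fixes the plane, which the Airy line ensemble lacks. We take the results of Aru, Lupu and Sep\'ulveda as input, and we prove no height gap lemma for the Airy surface. The idea of improving an optimal comparison constant through local shortcuts comes from Gwynne and Miller \cite{GM}, and our local modification is in the spirit of \cite{AG}. Lemma~\ref{Lem.Decouple} is a variant of an argument in \cite{MQ}. Sharper four-arm estimates, for global clusters, are in \cite{BGNQ}. Section~\ref{Sec.Airy} adapts the coupling method of \cite{BEYY,LSY} and the characteristics of \cite{AH}.

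\medskip

The paper is organized as follows. Section~\ref{Sec.Prelim} defines the perturbed field and collects estimates for the metric graph GFF. Section~\ref{Sec.Gap} shows how the constant $\lambda$ enters, and Section~\ref{Sec.Arm} proves the four-arm bounds. Section~\ref{Sec.Compare} establishes the comparison of level sets, and Section~\ref{Sec.Airy} the decomposition of the Airy surface. Section~\ref{Sec.Proof} deduces Theorem~\ref{Thm.Main}.

\section{Definitions and preliminary results}\label{Sec.Prelim}

We write $B(x,r)$ for a ball, $cB$ for the concentric ball of $c$ times the radius, and $A(x;s,r)$ for the closed annulus with radii $s<r$. A \emph{circuit} is a simple closed path. Throughout, $\lambda=\sqrt{\pi/8}$.

\subsection{The metric graph GFF}
Let $S$ be a square with corners in $\mesh\Z^2$. The metric graph GFF $G_S$ is the zero-boundary discrete GFF on $S\cap\mesh\Z^2$ with unit conductances, extended along the edges by independent Brownian bridges. Sets such as $\{G_S>v\}$ are subsets of the union of the edges.

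Fix a square $D$ with integer corners. Let $1/\mesh\to\infty$ through the integers, and couple $G=G_D$ so that it converges to a GFF $\Phi_D$ on $D$. For $a>0$, let $\FPS^a_\mesh$ be the set of points joined to $\partial D$ in $\{G\le a\}$. We use the following known facts.
\begin{enumerate}
\item[(F1)] The clusters of $\Phi_D$ are disjoint compact subsets of $D$, and finitely many exceed any given diameter. They are conformally covariant functions of $\Phi_D$, distributed as closures of loop soup clusters. For each $k$, the $k$-th largest component of $\{G\ne0\}$ converges in probability, in the Hausdorff metric and with its sign, to the $k$-th largest cluster \cite[Theorems 1--3]{ALS3}.
\item[(F2)] Jointly with the field, $\FPS^a_\mesh$ converges in the Hausdorff metric to the first passage set $\FPS^a$ of $\Phi_D$. This set is a function of $\Phi_D$ and is strictly increasing in $a$. It is the closure of a union of chains of Brownian paths attached to $\partial D$ \cite{ALS1}, \cite[Sections 4 and 5]{ALS2}.
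\item[(F3)] The components of $D\setminus\FPS^{2\lambda k}$ are bounded by the loops of the nested CLE$_4$ at which the height first reaches $2\lambda k$. For $k=1$ these are the outer boundaries of the positive clusters that no other positive cluster surrounds \cite[Section 3]{ALS3}. The largest diameter of a component tends to $0$ as $k\to\infty$, by \cite[Lemma 2.1]{APP}.
\end{enumerate}

We also use two standard properties. The first is the Cameron--Martin formula. If $f$ vanishes on $\partial S$ and has Dirichlet energy $\|f\|_\nabla^2$, then $G_S+f$ has density $\exp(\ang{G_S,f}_\nabla-\frac12\|f\|_\nabla^2)$ with respect to $G_S$. The two laws are thus within $\|f\|_\nabla$ in total variation, and
\begin{equation}\label{Eq.CM}
\P(G_S+f\in E)\le \P(G_S\in E)^{1-\theta}\,e^{\|f\|_\nabla^2/2\theta},\qquad 0<\theta<1 .
\end{equation}
Multiplying by a cutoff, we may apply this to any Lipschitz $f$ when $E$ depends on an interior region. The second is the Markov property. For $S\subset S'$ we have $G_{S'}=G_S+\hh$ on $S$, with $\hh$ harmonic and independent of $G_S$. On a fixed concentric fraction of $S$, the Lipschitz constant of $\hh$ times the side of $S$ has sub-Gaussian tails, uniformly in $S$, $S'$ and $\mesh$.

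\begin{lemma}\label{Lem.Glue}
Fix a compact $\K\subset D$, $v\in\R$, and small $\e,p>0$. There are $\e',M>0$ such that, for small $\mesh$, the following hold with probability at least $1-p$.
\begin{enumerate}
\item[(a)] If two points of $\K$ are within $\e'$ of each other and each lies on a path of diameter $\e$ in $\{G>v\}$, then they are joined in $\{G>v\}$ by a path of diameter at most $\e$.
\item[(b)] Every ball of radius $\e/10$ centered in $\K$ is surrounded by a circuit in $\{G>-M\}$ and by a circuit in $\{G<M\}$, both of diameter at most $\e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $M$. By (F1) and \eqref{Eq.CM}, within a compact set, paths of a given diameter in $\{G>M\}$ and in $\{G<M\}$ are at a distance that is bounded below in probability. By (F2), any limit of paths of the first kind therefore avoids $\FPS^M$. It follows from (F3) that, for large $M$, the set $\{G>M\}$ is unlikely to cross a given annulus.

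For (a) we may take $v=0$, by \eqref{Eq.CM}. If (a) is false, it fails with probability bounded below along a sequence $\mesh,\e'\to0$, for two points of a fixed ball $B(z,\e/100)$. Subtract from $G$ a large multiple of a nonnegative bump that vanishes on $B(z,\e/5)$ and equals one on $A(z;\e/4,\e/3)$. By the first paragraph, with probability bounded below the two points now lie in positive components confined to $B(z,\e/3)$. These components are distinct and have diameter at least $\e/10$. By \eqref{Eq.CM}, this contradicts (F1).

For (b), fix one of finitely many small annuli. By (F3), when $M$ is large, $\FPS^{M-1}$ is likely to contain a continuum that separates its two boundary circles. Take a fine closed chain of points of this continuum that winds around the center. Move the points into $\FPS^{M-1}_\mesh$ by (F2), and join consecutive ones using (a) for $-G$. This gives the circuit in $\{G<M\}$. The other circuit follows by symmetry.
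\end{proof}

We call the argument of the last paragraph \emph{gluing}. It shows that every path in a cluster, or in $\FPS^a\cap D$, is a uniform limit of paths in the corresponding discrete set.

Part (b) is used as follows. Let $Y\subset\K$ be a continuum. We say that $f$ \emph{raises} $Y$ if $f\ge M$ on the $\e$-neighborhood of $Y$. Cover $Y$ by the interiors of finitely many circuits and keep the maximal ones. Their union is a connected subset of $\{G+f>0\}$, and it meets every path of diameter greater than $\e$ that meets $Y$. Similarly, $f$ \emph{lowers} $Y$ if $f\le-M$ on this neighborhood. In that case no path of diameter greater than $\e$ in $\{G+f>0\}$ meets $Y$.

\subsection{The perturbed field}
\begin{definition}\label{Def.Noise}
Let $U$ be open with closure in $D$, let $n\to\infty$, and let $\mesh\le\rho$ both be of size $n^{-1+o(1)}$. A continuous random function $\xi=\xi_n$ on $U$ is an \emph{admissible noise} if:
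\begin{enumerate}
\item[(N1)] its restrictions to sets at distance greater than $\rho$ are independent;
\item[(N2)] $\sup_U|\xi|/\log n\to0$ in probability;
\item[(N3)] within $\rho$ of each $z\in U$ there is a horizontal lattice line, with reflection $\sigma$, such that $\xi$ and $-\xi\circ\sigma$ can be coupled to be uniformly $o(1)$-close on $B(z,n^{-3/4})$ with probability $1-o(1)$. This holds locally uniformly in $z$.
\end{enumerate}
For such a noise, independent of $G$, the \emph{perturbed field} is
\[
\psi(z)=\frac{\sum_{x}\vartheta(z-x)G(x)}{\sum_x\vartheta(z-x)}+\xi(z).
\]
The sums are over vertices, $\vartheta=\vartheta_n\ge0$ is radial and supported in $B(0,\rho)$, and the denominator is assumed positive.
\end{definition}

Until the end of Section~\ref{Sec.Compare}, all balls lie in a fixed compact subset of $U$ and have radius at least $n^{-0.95}$. Estimates hold uniformly over such balls for $n$ large, where $n$ is chosen after all constants and ratios of radii. Centers are moved to vertices when convenient. A path is \emph{positive} if $G>0$ on it. If $E$ is determined by $(G,\xi)$ on a ball $B$, we put
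\[
\Pb_B(E)=\sup_{S\supset2B,\ a\in\R}\P\big((G_S+a,\xi)\in E\big),
\]
and we omit $B$ when it is clear.

\subsection{Estimates across scales}
Let $\Arm(x;s,r)$ be the event that two different components of $\{G>0\}\cap A(x;s,r)$ join the two boundary circles. It implies the same event in every concentric subannulus.

We call the scale $r$ around $x$ \emph{$(\e,\e')$-glued} if Lemma~\ref{Lem.Glue}(a) holds on $A(x;r,2r)$ with $v=0$ and with lengths multiplied by $r$. We call it \emph{$(\e,M)$-tame} if either $\Arm(x;r,2r)$ fails, or the following two conditions hold. First, Lemma~\ref{Lem.Glue}(b) holds on $A(x;r,2r)$, with lengths multiplied by $r$. Second, the harmonic extension $\hh$ of $G$ into the square of half-side $r$ about $x$ satisfies $\sup|\hh|+r\operatorname{Lip}\hh\le M$ on $B(x,r/2)$. For $\e\le1/10$ these events are determined on $A(x;r/4,4r)$.

\begin{lemma}\label{Lem.Tame}
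Given $\e\le1/10$ and $p>0$, there are $\e'$ and $M$ such that a scale fails to be glued and tame with $\Pb$-probability at most $p$.
\end{lemma}
\begin{proof}
Write $G_S+a=G_{S_0}+\hh_0$ on the square $S_0$ of half-side $5r$. The rescaled Lipschitz constant of $\hh_0$ on $B(x,4r)$ is tight. Hence the two conditions of tameness are likely to hold for $G-\hh_0(x)$, with some constant $M_0$. If $\hh_0(x)>M_0$, positive circuits then make the scale glued and make $\Arm(x;r,2r)$ fail. If $\hh_0(x)<-M_0$, there are no long positive paths, with the same consequences. If $|\hh_0(x)|\le M_0$, the scale is tame with $M=2M_0$, and it is likely to be glued by Lemma~\ref{Lem.Glue}(a) and \eqref{Eq.CM}.
\end{proof}

\begin{lemma}\label{Lem.Decouple}
For $\theta\in(0,1/2]$ there is $\Lambda=\Lambda(\theta)\ge10$ with the following property. Let $B_1,\dots,B_k$ be balls with $2\Lambda B_1\subset S$ and $2\Lambda B_{i+1}\subset B_i$. Let $E_i$ be determined on $B_i\setminus2\Lambda B_{i+1}$, where $B_{k+1}=\emptyset$. Then, for $G=G_S+a$,
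\[
\P(E_1\cap\dots\cap E_k)\le\prod_{i=1}^k2\,\Pb_{B_i}(E_i)^{1-\theta}.
\]
\end{lemma}
\begin{proof}
Let $r_i$ be the radius of $B_i$, and let $S_i$ be the concentric square of half-side $\Lambda r_i$. Let $\hh_i$ be the harmonic extension of $G$ into $S_i$, and put $o_i=r_i\operatorname{Lip}_{2B_i}\hh_i$. The increments $\hh_i-\hh_{i-1}$ are independent. So $o_i\le\Lambda^{-1}\sum_{l\le i}2^{l-i}Y_l$ with $Y_l$ independent and uniformly sub-Gaussian. By \eqref{Eq.CM} and (N1), the probability of $E_i$ given the fields outside $S_i$ is at most $\Pb(E_i)^{1-\theta/2}e^{Co_i^2/\theta}$. Successive conditioning and H\"older's inequality give
\[
\P\Big(\bigcap E_i\Big)\le\prod_i\Pb(E_i)^{1-\theta}\cdot\Big(\E\, e^{C\theta^{-2}\sum_io_i^2}\Big)^{\theta/2}.
\]
Since $\sum o_i^2\le4\Lambda^{-2}\sum Y_l^2$, the last factor is at most $2^k$ for large $\Lambda$.
\end{proof}

Put $\beta=100\Lambda(1/2)$ and $r_j=\beta^{-j}r$. If $E_j$ is determined on $A(x;r_j/4,4r_j)$ and $\Pb(E_j)\le p$, a union bound gives
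\begin{equation}\label{Eq.LD}
\Pb_{B(x,r)}(\text{at least half of }E_1,\dots,E_L\text{ occur})\le(4p^{1/4})^L.
\end{equation}

\section{Crossings and the height gap}\label{Sec.Gap}

We first show that a path in $\{G>0\}$ can cross a path in $\{G<a\}$ precisely when $a>2\lambda$. We then use the symmetry of the noise to place $\psi$ halfway between these levels. Two sets \emph{form a cross} in $\Theta$ if the first crosses $\Theta_h$ horizontally and the second crosses $\Theta_v$ vertically. By changing $\Theta$, the dimensions of the rectangles can be perturbed freely.

\begin{lemma}\label{Lem.NoCross}
The following events have probability tending to $0$ as $\mesh\to0$.
\begin{enumerate}
\item[(a)] A fixed closed topological annulus in $D$ contains a positive circuit separating its boundaries, and $\{G<2\lambda\}$ joins two fixed continua $Y_1,Y_2\subset D$ that lie strictly inside and strictly outside the annulus.
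\item[(b)] The sets $\{G>0\}$ and $\{G<2\lambda\}$ form a cross in a fixed $\Theta$ with image in $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose (a) has probability bounded below along a sequence. Enlarge $Y_2$ to include a loop so close to $\partial D$ that $\FPS_\mesh^{2\lambda}$ is very likely to meet it. Lower $Y_2$ without changing $G$ on the annulus. The first passage set of the new field reaches $Y_1$, which is still surrounded by a positive circuit. By \eqref{Eq.CM} the same happens for $G$ with probability bounded below. In the limit, $\FPS^{2\lambda}$ has a point strictly inside the outer boundary of a positive cluster, contrary to (F3).

For (b), raise the image of the left, top and right sides of $[-3,3]\times[-1,3]$. This closes the positive crossing into a circuit that separates $\Theta([-1,1]\times\{2\})$ from $\Theta([-1,1]\times\{-2\})$. Now apply (a) and \eqref{Eq.CM}.
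\end{proof}

\begin{lemma}\label{Lem.Cross}
For each $\delta>0$ there are $\Theta$ and $p_0>0$ such that, for small $\mesh$, the sets $\{G>0\}$ and $\{G<2\lambda+2\delta\}$ form a cross in $\Theta$ with probability at least $p_0$.
\end{lemma}
\begin{proof}
By (F2) and (F3), $\FPS^{2\lambda+\delta}$ contains a simple arc from the inside to the outside of the outer boundary $\Gamma$ of some positive cluster. The loop $\Gamma$ is simple. Take a thin annular neighborhood of $\Gamma$ and a subarc that crosses it, and cut the annulus open along a strip disjoint from this subarc. In the resulting rectangle, $\Gamma$ and the subarc cross in different directions, each avoiding the other pair of sides. So they form a cross, with room to spare, in one of countably many $\Theta$. Choose one for which this has positive probability, and apply gluing.
\end{proof}

\begin{definition}
A pair $(\Theta,t)$ is a \emph{$\delta$-overpass} if $\{G>t\}$ crosses $\Theta_h$ horizontally and $\{\psi<t+\lambda+\delta\}$ crosses $\Theta_\square$ vertically.
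\end{definition}

\begin{lemma}\label{Lem.Overpass}
Given $\delta,\e,p>0$, there are $M$ and a finite family $\mathcal T$ of embeddings such that the following holds for $r\le n^{-4/5}$, outside an event of $\Pb$-probability at most $p$. If $\Arm(x;r,2r)$ occurs, then every ball of radius $\e r$ in $A(x;r,2r)$ contains a $\delta$-overpass $(x+r\Theta,t)$ with $\Theta\in\mathcal T$ and $t\in\frac\delta4\Z\cap[-M,M]$.
\end{lemma}
\begin{proof}
Put $\delta'=\delta/4$. First let $G=G_S$, where $S$ is a square of side a small fixed multiple of $r$, symmetric about a line from (N3). With probability $p_0$ it contains the cross of Lemma~\ref{Lem.Cross} for $\delta'$. If $\{\psi<\lambda+\delta'\}$ crosses $\Theta_\square$ vertically, we have an overpass with $t=0$. Otherwise $\{\psi\ge\lambda+\delta'\}$ crosses $\Theta_\square$ horizontally. Then $(-G,-\psi)$ has a $\frac32\delta'$-overpass with $t=-2\lambda-2\delta'$, with the two coordinates exchanged. One of the two cases has probability at least $p_0/2$. By (N3) and the symmetry of $G_S$, in either case $(G,\psi)$ has a $2\delta'$-overpass, of one of two fixed shapes and levels, with probability at least $p_0/3$.

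Now consider any law $G_{S'}+a$. It suffices to treat finitely many balls. Place $k$ well-separated squares as above in each. Given $G$ outside the squares, the fields in them are independent. By Markov's inequality, it is likely that in half of the squares the harmonic part has rescaled Lipschitz constant at most some $M_1$, independent of $k$. By \eqref{Eq.CM}, each such square contains an overpass with conditional probability at least some $p_1>0$, independent of $k$. Its level is shifted by the central value of the harmonic part. For large $k$, some square is therefore likely to succeed.

The shifts differ by tight amounts from the value $\hh(x)$, which is bounded on $\Arm(x;r,2r)$ at a tame scale. Finally, round $t$ down to $\delta'\Z$, and relax the rectangles slightly to absorb the $o(r)$ dependence of the squares on $n$.
\end{proof}

\section{Four-arm bounds}\label{Sec.Arm}

In this section we bound the probability of $\Arm$, and we show that its exponent increases strictly when a high path of $\psi$ is also required. In both proofs $K=r/s$ is large, and scales are of the form $\beta^{-j}r$.

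\subsection{The exponent two}
\begin{lemma}\label{Lem.Arm}
For every $\theta>0$ there is $C$ such that $\Pb(\Arm(x;s,r))\le C(s/r)^{2-\theta}$.
\end{lemma}
\begin{proof}
It suffices to prove the bound $K^{-2+O(\theta)}$. Step 1 treats an average over centers, and Step 2 removes the average.

\step1 Let $r'\in[K^{-\theta}r,r]$, and let $G=G_{S'}$ for a square $S'$ of half-side $10r'$. Let $\mathcal X$ be a maximal $s$-separated set of vertices within $r'$ of its center. We claim that
\begin{equation}\label{Eq.Average}
\sum_{x\in\mathcal X}\P(\Arm(x;s,r'/4))\le K^{O(\theta)}.
\end{equation}
For a scale $s_1$ around $x$, let $\chi_x\ge0$ be a rescaled bump, equal to one on $A(x;s_1,2s_1)$ and supported in $A(x;s_1/2,3s_1)$. Put $Z_x=\ang{G,\chi_x}_\nabla/\|\chi_x\|^2_\nabla$. Apply Lemma~\ref{Lem.Tame} and \eqref{Eq.LD} with $p$ small depending on $\theta$. Outside probability $K^{-3}$, there is a $(1/10,\e')$-glued scale $r_1\in[K^{-3\theta}r,K^{-2\theta}r]$, and a $(1/10,M)$-tame scale $s_1\in[4s,K^\theta s]$ with $|Z_x|\le M$.

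Suppose also that $\Arm(x;s,r'/4)$ occurs. Follow its two arms outward until they first reach radius $3r_1/2$. Choose balls $b_1,b_2$ of radius $\e'r_1/4$ containing the two points reached, and a ball $V$ of radius $3r_1$ centered near $x$. We take all three centers in a grid of spacing $\e'r_1/10$. Let $F$ be the increasing event that a component of $\{G>0\}\cap V$ of diameter greater than $r_1/5$ meets both $b_1$ and $b_2$.

The event $F$ holds for $G+M\chi_x$, because the circle of radius $3s_1/2$ is raised. It fails for $G-M\chi_x$. Indeed, a component as in $F$ would avoid the lowered circle and be glued to both arms, so it would join them in the annulus. Thus, given $G-Z_x\chi_x$, the value of $Z_x$ at which $F$ switches lies in $[-2M,2M]$.

The expected Gaussian density of $Z_x$ at the switching value equals
\[
I(\chi_x):=\frac d{dt}\Big|_{t=0}\P(G+t\chi_x\in F)=\E[\mathbf 1_F\ang{G,\chi_x}_\nabla].
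\]
So a switch in $[-2M,2M]$ has probability at most $CI(\chi_x)$. The functional $I$ is linear, and it is nonnegative on nonnegative functions. We have $\sum_x\chi_x\le CK^{2\theta}\chi$ for a bump $\chi$ of bounded energy. Hence $\sum_xI(\chi_x)\le CK^{2\theta}$. There are $K^{O(\theta)}$ choices of $(r_1,s_1,V,b_1,b_2)$, which proves \eqref{Eq.Average}.

\step2 Let $\pi(r')$ be the probability of $\Arm(x;s,r'/4)$ for the zero-boundary field in the square of half-side $r'$ about $x$. By the Markov property and \eqref{Eq.CM}, each term of \eqref{Eq.Average} is at least $c\,\pi(r')^{1/(1-\theta)}$. Therefore $\pi(r')\le K^{-2+O(\theta)}$.

Under any law $G_S+a$, outside probability $K^{-3}$, some scale $r'\in[K^{-\theta}r,r/\beta]$ is tame. On $\Arm(x;s,r)$ the harmonic part in the corresponding square is then bounded, with bounded rescaled Lipschitz constant. Condition on it, apply \eqref{Eq.CM}, and sum over $r'$.
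\end{proof}

\subsection{A strict improvement}
For parameters $\delta,\e_0>0$, let $\Pass(x;s,r)$ be the event that some path crosses $A(x;s,r)$ and has the following two properties:
\begin{itemize}
\item $\psi\ge\lambda+\delta$ on the path;
\item each of its points $z$ is within $\e_0|z-x|$ of a positive path of diameter $|z-x|/10$.
\end{itemize}
Put $\Arm^*=\Arm\cap\Pass$. This event passes to subannuli and is determined on $A(x;s/2,2r)$.

\begin{proposition}\label{Prop.Gain}
For every $\delta>0$ there are $\e_0,\kappa\in(0,1)$ and $C$ such that, for $r\le n^{-4/5}$,
\[
\Pb(\Arm^*(x;s,r))\le C(s/r)^{2+\kappa}.
\]
\end{proposition}
\begin{proof}
Step 1 constructs a finite list of shifts at each scale. Step 2 shows that one of them destroys $\Pass$ at that scale and preserves $\Arm$. Step 3 counts. We consider the $L=\log_\beta K-O(1)$ scales $r'$ with $A(x;r'/4,4r')\subset A(x;s,r)$, and we measure lengths in units of $r'$.

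\step1 Fix $p$ with $4(5p)^{1/4}\le\beta^{-3}$. Choose $\e_1$, and then $\e_2<\e_1$, so that a scale is $(1/10,\e_1)$-glued and $(\e_1/4,\e_2)$-glued, each outside probability $p$. Divide the circle of radius $3/2$ into equal arcs $I$ of length $\ell\le\e_2/100$. Let $R_I$ be the polar rectangle obtained by thickening $I$ radially by $\ell$ on each side. By Lemma~\ref{Lem.Overpass}, outside probability $p$, on $\Arm$ the interior of each $R_I$ contains a $\delta/2$-overpass $(\Theta^I,t_I)$ from a fixed finite list.

Extend each possible $\Theta^I$ to a homeomorphism $(a,b)\mapsto\Theta^I(a,b)$ of $[-4,4]^2$ onto $R_I$. We do this so that $\{a=\pm4\}$ go to the two circular sides and $(0,\pm4)$ go to the endpoints of $I$. Put
\begin{align*}
Y_I^+&=\Theta^I\big(\{|a|=4\}\cup\{|a|\ge3,\ |b|\le1\}\big),\\
Y_I^-&=\Theta^I\big(\{|a|\le2,\ |b|=2\}\cup\{a=0,\ |b|\ge2\}\big).
\end{align*}
Given a set $\mathcal O$ of arcs, let $Y^+=\bigcup_{I\in\mathcal O}Y_I^+$ and $Y^-=\bigcup_{I\in\mathcal O}Y_I^-\cup\bigcup_{I\notin\mathcal O}I$.

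Take $\e_0\le\ell/100$ so small that, for all these finitely many choices, $Y^+$ is at distance $10\e_0$ from $Y^-$ and from $\Theta^I_\square$, and $Y^-$ is at distance $10\e_0$ from $\Theta^I_h$, for all $I\in\mathcal O$. Choose $M\ge\max|t_I|$ so that the scale is $(\e_0,M)$-tame outside probability $p$. Let $\chi^\pm$ be smooth cutoffs that equal one within $3\e_0$ of $Y^\pm$ and vanish beyond $4\e_0$. Let $\chi_I$ be a cutoff that equals one on $\Theta^I([-3,3]^2)$ and is supported in the interior of $R_I$. Our list consists of the functions
\[
f=2M(\chi^+-\chi^-)-\sum_{I\in\mathcal O}t_I\chi_I .
\]
Finally, choose $M'$ so that $|\ang{G,f}_\nabla|\le M'$ for all $f$ in the list, outside probability $p$. Call the scale \emph{good} if none of these five exceptional events occurs. By \eqref{Eq.LD}, at least $L/2$ scales are good outside probability $CK^{-3}$.

\step2 Suppose $\Arm(x;s,r)$ holds, with components $P_1,P_2$. At a good scale, let $\mathcal O$ consist of the arcs for which $R_I$ meets $P_1\cup P_2$, and let $f$ be the resulting function. Add these functions to $G$ at any set of good scales. We check three things.

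\emph{The event $\Pass(x;r',2r')$ fails at each modified scale.} On $\Theta_\square^I$ we have $f\le-t_I$, and $\psi$ changes by $f+o(1)$. So the vertical crossing of each overpass now has $\psi<\lambda+\delta$. Together with $Y^-$, these crossings separate the two boundary circles. No positive path of diameter $1/10$ comes within $2\e_0$ of $Y^-$, because this neighborhood is lowered. A path as in $\Pass$ can thus meet neither part of the barrier.

\emph{The endpoints of each arm remain connected.} The set $P_i$ meets $\{f<0\}$ only in rectangles $R_I$ with $I\in\mathcal O$. An arm can enter or leave a maximal run of such rectangles only through its two circular sides. Both sides are raised. They are joined by the horizontal crossing of an overpass, which is now positive because $f\ge-t_I$ on $\Theta_h^I$. So the part of the arm between its first and last visits to the run can be replaced.

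\emph{The two arms remain disconnected in the annulus.} Let $U_i$ be the union, over the modified scales, of the closed $\ell$-neighborhoods of the rectangles that meet $P_i$. Every point of $U_i$ is within $5\ell$ of $P_i$, and the field was increased only inside $U_1\cup U_2$. By the first gluing property, near each modified circle $P_1$ and $P_2$ are at distance at least $\e_1$.

Suppose a new positive path joins the outer endpoint of the first arm to that of the second. Stop it at its first visit to $U_2$, if any, and start it at its last previous visit to $U_1$, if any. This piece was positive before the shift. We claim that it lies in $P_1$. This is clear if it starts at the original endpoint. Otherwise it starts within $5\ell$ of $P_1$ at a modified scale. It then has diameter at least $\e_1/2$, since it ends in $P_2\cup U_2$, and the second gluing property places it in $P_1$. By symmetry it also lies in $P_2$, a contradiction.

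\step3 Let $J$ be a set of scales. Let $F_J$ be the event that $\Arm(x;s,r)$ holds and $\Pass(x;r',2r')$ fails exactly for $r'\in J$. By Step 2, if $\Arm^*$ holds and all scales in $J$ are good, one of at most $C^{|J|}$ deterministic shifts moves the configuration into $F_J$. The Cameron--Martin factor of this shift is at least $C^{-|J|}$ there. Hence, for a constant $C_0$,
\[
\P(\Arm^*,\text{ all scales in $J$ are good})\le C_0^{|J|}\,\P(F_J).
\]
The events $F_J$ are disjoint. Multiplying by $C_0^{-|J|}$ and summing over $J$, we get
\[
\E\big[\mathbf 1_{\Arm^*}(1+C_0^{-1})^{\#\text{good scales}}\big]\le\P(\Arm).
\]
Thus $\P(\Arm^*)\le(1+C_0^{-1})^{-L/2}\P(\Arm)+CK^{-3}$. Lemma~\ref{Lem.Arm} with small $\theta$ completes the proof.
\end{proof}

\section{Comparison of level sets}\label{Sec.Compare}

\subsection{Main proposition}
The following universality statement is the main ingredient of Theorem~\ref{Thm.Main}.

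\begin{proposition}\label{Prop.Compare}
Let $\psi$ be as in Definition~\ref{Def.Noise}. Fix $u\in\R$, $\e>0$, a compact $\K\subset U$ and a sequence $\delta_n\to0$. With probability tending to one, every path in $\K$ of diameter at least $\e$ on which $\psi\ge u-\delta_n$ is within uniform distance $\e$ of a path on which $G>u-\lambda$.
\end{proposition}

\subsection{Proof of Proposition~\ref{Prop.Compare}}
In Step 1 we reduce the claim to the absence of certain singular points. In Step 2 we follow a singular point down the scales. In Step 3 we show that almost every move forces an unlikely event, and in Step 4 we take a union bound.

\step1 Call a component of $\{G>v\}$ a \emph{$v$-component}. Among the $v$-components of diameter at least $R$, consider those nearest to a point $x$. We call $x$ \emph{$(R,v)$-singular} unless there is exactly one of them and it is within $R/10$ of $x$. By connectedness, a path without $(R,v)$-singular points has the same nearest component throughout.

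We will prove the following for every $\delta>0$ and every small fixed $R_0$, with $v_0=u-\lambda-2\delta$.
\begin{equation}\label{Eq.NoSingular}
\parbox{0.82\textwidth}{With probability tending to one, no path $\gamma\subset\K$ of diameter at least $10R_0$ on which $\psi\ge u-\delta$ contains an $(R_0,v_0)$-singular point.}
\end{equation}
This suffices. Take $\e'\le\e/10$ from Lemma~\ref{Lem.Glue}(a), for the level $u-\lambda$ and the diameter $\e/10$. For $x$ in a grid of spacing $\e'/100$, consider the event that $\{G>v\}$ joins $B(x,\e'/10)$ to $\partial B(x,\e/5)$. It is monotone in $v$. By the total variation bound, for small $\delta$ all these events are likely to agree at $v=v_0$ and $v=u-\lambda$. Take $R_0\le\e'/100$. By \eqref{Eq.NoSingular}, our path stays within $R_0/10$ of one $v_0$-component. So each of its points is within $\e'/5$ of a path of diameter $\e/10$ in $\{G>u-\lambda\}$, and gluing finishes the argument.

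\step2 Let $\gamma$ be a path as in \eqref{Eq.NoSingular}, and let $R'\le R\le R_0$. Suppose that $x\in\gamma$ is $(R,v)$-singular, or that no $v$-component of diameter at least $R$ comes within $R'$ of $x$. Then
\begin{equation}\label{Eq.Descent}
\gamma\cap B(x,2R)\text{ contains an $(R',v)$-singular point.}
\end{equation}
Indeed, otherwise a subpath from $x$ to $\partial B(x,2R)$ stays within $R'/10$ of a single nearest component. This component has diameter at least $R$, which contradicts either hypothesis.

Take $\kappa,\e_0$ from Proposition~\ref{Prop.Gain}, and put $\theta=\kappa/100$ and $\Lambda=\Lambda(\theta)$. We will choose $K$ large, then an integer $q$ large, and then $\eta>0$ small. Put $R_i=K^{-i}R_0$ and $\omega=K^{1-q}$. Let $k$ be the first index with $R_k\le n^{-9/10}$.

Suppose $x_0\in\gamma$ is $(R_0,v_0)$-singular. From an $(R_i,v_i)$-singular point $x_i\in\gamma$ with $i<k$, we make one of two moves.
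\begin{itemize}
\item \emph{A jump.} Suppose some point of $\gamma\cap B(x_i,4R_i)$ is not within $\omega R_{i+1}$ of any $(v_i-\eta)$-component of diameter at least $R_{i+1}$. Put $v_{i+q}=v_i-\eta$, and use \eqref{Eq.Descent} to choose an $(R_{i+q},v_{i+q})$-singular point $x_{i+q}\in\gamma\cap B(x_i,5R_i)$.
\item \emph{An ordinary move.} Otherwise put $v_{i+1}=v_i$, and choose an $(R_{i+1},v_{i+1})$-singular point $x_{i+1}\in\gamma\cap B(x_i,2R_i)$.
\end{itemize}
Let $y_i$ be a point of $R_i\Z^2$ nearest to $x_i$.

Increments of $G$ over distance $3\rho$ have variance $o(\log n)$. By a Gaussian union bound and (N2), with probability tending to one, $|\psi(z)-G(z')|=o(\log n)$ whenever $|z-z'|\le2\mesh$. Then $\gamma$ is within $2\mesh$ of a lattice path on which $G\ge u-o(\log n)$. No jump can go below this level. So there are only $o(k)$ jumps.

\step3 Consider an ordinary move. Write $x=x_i$, $y=y_{i+1}$, $R=R_i$, $r=R_{i+1}$ and $s=100\Lambda r$. Subtract $v_i$ from $G$, so that the current level is $0$ and $\psi\ge\lambda+\delta$ on $\gamma$. Call a point $z$ \emph{irregular} if one of the following holds:
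\begin{enumerate}
\item[(i)] two different components of $\{G>0\}\cap B(z,r)$ join $B(z,3\omega r)$ to $\partial B(z,r/5)$;
\item[(ii)] $\{G>-\eta\}$ joins $B(z,\omega r)$ to $\partial B(z,r/3)$, but $\{G>0\}$ does not join $B(z,2\omega r)$ to $\partial B(z,r/4)$.
\end{enumerate}
Given $K$, we can choose $q$ and $\eta$ so that $\omega\le\e_0$ and
\begin{equation}\label{Eq.Irregular}
\Pb\big(B(y_i,5R)\text{ contains an irregular point}\big)\le K^{-4}.
\end{equation}
For (i) this follows from Lemma~\ref{Lem.Tame}. For (ii), one of finitely many increasing events must hold for $G+\eta$ and fail for $G$, which has probability $O(\eta)$.

Suppose there is no irregular point in $B(y_i,5R)$ at distance at least $s$ from $y$. Let $z\in\gamma\cap B(x,4R)$ with $|z-y|\ge s$. Since the move is ordinary and (ii) fails, some $0$-component $P(z)$ joins $B(z,2\omega r)$ to $\partial B(z,r/4)$. Since (i) fails, $P(z)$ is unique and locally constant in $z$. For the same reason, $z$ is not $(R,0)$-singular if $P(z)$ has diameter at least $R$.

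Follow $\gamma$ from $x$ to $\partial B(x,4R)$. This subpath must visit $B(y,s)$, since otherwise $P(x)$ would have diameter at least $R$. Its part after the last visit has diameter at least $3R/2$. It stays within $2\omega r$ of a single component $P_1$, of diameter at least $R$. This part realizes $\Pass(y;4s,3R/2)$.

Let $d$ be the least number of the form $2^js$, $j\ge0$, with $d\ge|x-y|$. Then $d\le5R$. We claim that
\begin{equation}\label{Eq.TwoArms}
\Arm^*(y;4s,d/4)\cap\Arm^*(y;4d,R/3)
\end{equation}
occurs, where an event is dropped if the ratio of its radii is below $100$.

For the first event we have $|x-y|>d/2$. The component $P(x)$ follows $\gamma$ from $x$ to $B(y,s)$, and it has diameter less than $R$ because $x$ is singular. So it differs from $P_1$, and both cross the annulus. For the second event, $P_1$ comes within $3d\le R/10$ of $x$. As $x$ is singular, the nearest component of diameter at least $R$ is not unique. Hence two such components meet $B(y,4d)$.

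Let $E_i$ be the event that $B(y_i,5R)$ contains an irregular point at distance at least $s$ from $y$, or that \eqref{Eq.TwoArms} holds for some dyadic $d\le5R$. We have shown that an ordinary move forces $E_i$. The definition of $E_i$ involves only $y_i$, $y_{i+1}$ and $v_i$. It is determined on $B(y_i,8R)\setminus B(y,s/2)$.

Shrink the two annuli in \eqref{Eq.TwoArms} by constant factors and apply Lemma~\ref{Lem.Decouple}. With \eqref{Eq.Irregular}, Lemma~\ref{Lem.Arm} and Proposition~\ref{Prop.Gain}, this gives for large $K$
\begin{equation}\label{Eq.Cost}
\Pb(E_i)^{1-\theta}\le K^{-2+7\theta},\qquad\text{and}\qquad\Pb(E_i)^{1-\theta}\le K^{-2-\kappa+7\theta}\quad\text{if }2R_i\le n^{-4/5}.
\end{equation}

\step4 Record the indices of the jumps and all the points $y_i$. This record determines the levels $v_i$. There are $e^{o(k)}$ choices for $y_0$, for the indices of the jumps, and for their displacements. There are at most $CK^2$ choices for each ordinary move.

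For a fixed record, Lemma~\ref{Lem.Decouple} applies to the events $E_i$ of the ordinary moves, with the balls $B(y_i,8R_i)$. The second bound in \eqref{Eq.Cost} holds for $k/9-o(k)$ of them. So the probability that \eqref{Eq.NoSingular} fails is at most
\[
o(1)+e^{o(k)}(2CK^{7\theta})^kK^{-\kappa k/9}.
\]
Since $\theta=\kappa/100$, this tends to $0$ when $K$ is large. \qed

\section{Decomposition of the height function}\label{Sec.Airy}

We now show that the Airy surface is of the form treated above. Put $n=T^{3/2}$, $m=e^{\sqrt{\log n}}$ and
\[
\mesh=1/\lceil nm\rceil,\qquad w=m/n,\qquad \ell=m^{20}/n,\qquad\rho_0=m^{50}/n,\qquad\rho=m^{60}/n.
\]
Let $\vartheta$ be a fixed smooth radial probability density, rescaled to have support in $B(0,\rho_0)$.

\begin{proposition}\label{Prop.Decomp}
Let $U$ be a rectangle with closure in $\HH$. One can couple $\mathcal A$ with a GFF $\Phi$ on $\HH$ and an admissible noise $\xi$ independent of $\Phi$ so that the following holds. There is a parametrization $z\mapsto(\mathsf p(z),\pi^{-1/2}\psi^*(z))$, $z\in U$, of a piece of the surface of $H_T$ such that
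\[
\sup_U|\mathsf p(z)-z|,\qquad\sup_U|\psi^*-\vartheta*\Phi-\xi|,\qquad\ang{\sqrt\pi H_T-\Phi,\varphi}
\]
tend to $0$ in probability, for every $\varphi\in C_c^\infty(U)$.
\end{proposition}

In this section $Q$ denotes a power of $\log n$ that may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-C})$ for every $C$. The point $z=t+\im y$ ranges over a fixed compact neighborhood of $\overline U$. Martingales are stopped when the bounds used for their brackets fail.

\subsection{Dyson Brownian motion}
Let $\bar h(x)=\frac{2n}{3\pi}(-x)^{3/2}$ for $x\le0$. Define $y_i\ge0$ by $\bar h(-y_i^2)=i$, and put $J_i=(y_{i-1},y_i]$. A white noise $W$ on $\HH$ defines independent Brownian motions $dB_i=|J_i|^{-1/2}W(dt\times J_i)$. Let $X_1>\dots>X_N$ be the stationary solution of
\begin{equation}\label{Eq.DBM}
dX_i=\sqrt{\frac2n}\,dB_i+\frac2n\sum_{j\ne i}\frac{dt}{X_i-X_j}-\Big(\alpha X_i+\frac2\alpha\Big)dt,\qquad\alpha=(n/N)^{1/3}.
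\end{equation}
By the maximum principle the flow contracts the supremum norm, so $X$ is a function of the past of $W$. It is a rescaled stationary GUE process. As $N\to\infty$ with $n$ fixed, it converges in law, locally uniformly, to $T^{-1}\mathcal A_i(T^{1/2}t)$ \cite{CH}. We take $N$ as large as we please in terms of $n$, and we may therefore work with $X$ in place of $\mathcal A$.

Let $h_X(t,x)=\#\{i:X_i(t)\ge x\}$. Let $\bar h_N(x)$ be the mass above $x$ of the semicircle density $\frac n\pi(-x-\alpha^2x^2/4)_+^{1/2}$. We take $N$ so large that $\bar h_N$ and $\bar h$ may be interchanged on $[-n^{100},0]$.

The count $h_X(t,x)$ is distributed as a sum of independent Bernoulli variables. Its mean is $\bar h_N(x)+O(1)$ by \cite{GT}, and its variance is $O(\log(n+|x|))$ by \cite{Gus}. Bernstein's inequality and the tail bound of \cite{LR} show that w.o.p.
\begin{equation}\label{Eq.Rigid}
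|h_X(t,x)-\bar h_N(x)|\le\log^3(n+|x|),\qquad X_1(t)\le Qn^{-2/3}\qquad(x\in\R,\ |t|\le2n).
\end{equation}
To pass from a fine grid to all times, note that by reversibility an increment of $X_i$ is the average of a forward and a backward Brownian increment. So each $X_i$ has a Brownian modulus of continuity.

Put $\varphi_i=i-\frac12-\bar h(X_i)$. Define $\phi(t+\im y)$ to be piecewise linear in $\bar h(-y^2)$, with value $\varphi_i-\frac12$ at $i-\frac34$ and value $\varphi_i+\frac12$ at $i-\frac14$. Then $\phi$ parametrizes the surface of $h_X-\bar h$, and the interval $[i-\frac34,i-\frac14]$ corresponds to the wall on the $i$-th curve. By \eqref{Eq.Rigid}, the associated projection $\mathsf p$ moves points by at most $Q/n$. Moreover,
\[
\E[h(t,x)]=\tfrac13\big(2x^2\mathrm{Ai}^2-2x\mathrm{Ai}'^2-\mathrm{Ai}\,\mathrm{Ai}'\big)(x)=\tfrac2{3\pi}|x|^{3/2}+o(1)\qquad(x\to-\infty),
\]
by the computation in \cite[Section 3.2]{DFZ} and the two-term asymptotics of $\mathrm{Ai}$ and $\mathrm{Ai}'$. We may thus take $\psi^*=\sqrt\pi\phi+o(1)$.

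\subsection{The Gaussian part}
Extend $W$ to the plane so that it is odd in $y$, and let $P_\tau(y)=\tau/(\pi(\tau^2+y^2))$. Define
\[
L_t(\zeta)=\int\frac{h_X(t,x)-\bar h_N(x)}{x-\zeta}\,dx,\qquad H^w(z)=\frac1\pi\Im L_t\big((w+\im y)^2\big),
\]
and $k_z(s,y')=\mathbf 1_{s<t}P_{w+t-s}(y-y')$. With $w$ replaced by $0$, the pairing $\ang{W,k_z}$ defines a GFF $\Phi[W]$ on $\HH$. Indeed, its covariance at spatial frequency $\mathsf k$ is $e^{-|\mathsf k||t-t'|}/2|\mathsf k|$, which is that of $(-\Delta)^{-1}$.

\begin{lemma}\label{Lem.Gauss}
W.o.p., $\sup_z|\sqrt\pi H^w(z)-\ang{W,k_z}|\le Q/m$.
\end{lemma}
\begin{proof}
The function $L_t$ is $\sum_i\log(\zeta-X_i)$ minus its semicircle counterpart. It\^o's formula gives
\[
dL_t(\zeta)=-\sqrt{\frac2n}\sum_i\frac{dB_i}{\zeta-X_i}+\Big(\sqrt{4\zeta+\alpha^2\zeta^2}\,L_t'(\zeta)-\frac1nL_t'(\zeta)^2\Big)dt.
\]
Evaluate along $\zeta_s=(\tau+\im y)^2$, where $\tau=w+t-s$ decreases from $n$ to $w$. The term linear in $L'$ cancels, up to an error that vanishes with $\alpha$. By \eqref{Eq.Rigid} we have $|L_s'(\zeta_s)|\le Q/\tau$, so the quadratic term contributes at most $Q/m$. The initial value of $\Im L$ is at most $Q/n$ in absolute value.

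The imaginary part of the martingale is the integral against $W$, over $\HH$, of the function equal to $-(2/n|J_i|)^{1/2}\Im(\zeta_s-X_i)^{-1}$ for $y'\in J_i$. The integrand of $\sqrt\pi\ang{W,k_z}$ over $\HH$ is
\[
\sqrt\pi\big(P_\tau(y-y')-P_\tau(y+y')\big)=-\frac{2y'}{\sqrt\pi}\Im\frac1{\zeta_s+y'^2}.
\]
For $i\le n^{50}$ the prefactors differ by $O(y_i/i)$, and $|X_i+y'^2|\le Q/(ny_i)$. Also $|\zeta_s+y'^2|=|\tau+\im(y-y')||\tau+\im(y+y')|$. The squared $L^2$ distance between the integrands is therefore at most
\[
\frac Q{n^2}\int_w^\infty\frac{d\tau}{\tau^3}+\frac Qn\le\frac Q{m^2}.
\]
The term $Q/n$ also covers the regions $i>n^{50}$ and $\tau>n$. The exponential martingale inequality proves the claim on a polynomially fine grid. Both fields are w.o.p.\ H\"older continuous with polynomial constants, so it holds for all $z$.
\end{proof}

\subsection{The local part}
Let $F[W]=\phi-H^w$. We show that $F$ is nearly local and nearly odd under reflection.

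Given an index $k_*\asymp n$, let $\varsigma$ be the involution of the $y$-axis that maps $J_{k_*+j}$ affinely onto $J_{k_*+1-j}$, reversing orientation, for $-n^{1/3}<j\le\lceil n^{1/3}\rceil$. It fixes all other points. On these intervals, $\varsigma$ is within $O(n^{-4/3})$ of the reflection about $y_{k_*}$, and $|\varsigma'|=1+O(n^{-2/3})$. The noise $W^\varsigma=-|\varsigma'|^{1/2}\,W\circ\varsigma$ is white. Its Brownian motions satisfy $B^\varsigma_{k_*+1-j}=-B_{k_*+j}$ in this range of $j$.

\begin{lemma}\label{Lem.Local}
The following hold w.o.p.
\begin{enumerate}
\item[(a)] Let $\widetilde W$ equal $W$ on $B(z_0,\ell)$ and an independent white noise elsewhere. Then $|F[W]-F[\widetilde W]|\le m^{-1/3}$ on $B(z_0,2/n)$.
\item[(b)] If $|y-y_{k_*}|\le2n^{-3/4}$, then $|F[W](t+\im y)+F[W^\varsigma](t+\im\varsigma y)|\le m^{-1/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases it suffices to work near one point $z_0=t_0+\im y_0$, with $y_0\in J_k$. Put $\mathsf d=\pi/(ny_k)$ and
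\[
x_i(s)=-\mathsf d^{-1}\big(X_{k+i}(t_0+n\mathsf d^2s)+y_k^2\big),\qquad|i|\le m^{10},\quad-3m^2\le s\le m.
\]
Let $\widetilde X$ be the solution driven by the second noise. In case (a), define $\tilde x_i$ from it in the same way. In case (b), put $\tilde x_i=\mathsf d^{-1}(\widetilde X_{\tilde k-i}+y_{\tilde k}^2)$ with $\tilde k=2k_*+1-k$. Let $v_i=x_i-\tilde x_i$. Sums below are over $|j|\le m^{10}$. Step 1 lists the properties that we need, and Step 2 shows that $v$ is nearly constant.

\step1 By \eqref{Eq.Rigid} we have $|x_i-i|\le Q$. The semicircle law balances the confining force in \eqref{Eq.DBM}. Using \eqref{Eq.Rigid} for the omitted particles, we get for $|i|\le4m^6$
\begin{equation}\label{Eq.LocalSDE}
dx_i=\sqrt2\,d\mathsf b_i+\sum_{j\ne i}\frac{2\,ds}{x_i-x_j}+e_i\,ds,\qquad|e_i|\le\frac{C(|i|+Q)}{m^{10}}\le m^{-3}.
\end{equation}
The same holds for $\tilde x$, with the same Brownian motions $\mathsf b_i$.

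Next, for $|i|\le3m^6$, w.o.p.
\begin{equation}\label{Eq.Gaps}
\int_s^{s+1}\frac{ds'}{x_{i+1}-x_i}\le Q,
\end{equation}
and likewise for $\tilde x$. To see this, apply It\^o's formula to $\sum_{j\le i}g(x_j-i)$. Here $g$ is smooth and nondecreasing with bounded derivatives, vanishes below $-2Q$, and has $g'=1$ above $-Q$. Pairs $j,j'\le i$ contribute difference quotients of $g'$, whose total is at most a power of $\log n$. Pairs $j\le i<j'$ contribute nonpositive terms, among them $-2/(x_{i+1}-x_i)$. The sum itself and its martingale increment are bounded by a power of $\log n$, which gives \eqref{Eq.Gaps}.

Finally, let $p_{ij}=P_\mu(i-j)$ with $\mu=2wy_k/\mathsf d\asymp m$. The function $H^w$ is a Poisson average of $h_X-\bar h_N$. Writing this average as a sum over the curves, we obtain
\begin{equation}\label{Eq.Poisson}
H^w(t+\im y_{k+i})=\sum_jp_{ij}\varphi_{k+j}+O(Q/m),\qquad\varphi_{k+j}=j-x_j-\tfrac12+O(n^{-1/2}).
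\end{equation}
Apply Lemma~\ref{Lem.Gauss} to both noises. Their contributions from within distance $\ell$ cancel, exactly in case (a) and up to a negative power of $n$ in case (b). Over distances $O(m^6/n)$, the remaining contribution has increments of standard deviation $O(m^{-14})$. Hence
\begin{equation}\label{Eq.Flat}
\sum_jp_{ij}v_j(s)=a+O(Q/m)\qquad(|i|\le3m^6),
\end{equation}
where $a$ is the value of the left side at $i=0$ and $s=-3m^2$.

\step2 By \eqref{Eq.LocalSDE},
\[
\dot v_i=\sum_{j\ne i}c_{ij}(v_j-v_i)+O(m^{-3}),\qquad c_{ij}=\frac2{(x_i-x_j)(\tilde x_i-\tilde x_j)}\ge\nu p_{ij},
\]
where $\nu=c/m$ for a small constant $c$. Put $u_i=(v_i-a-m^{-1/2})_+\le Q$. Split off the rates $\nu p_{ij}$ and use \eqref{Eq.Flat}. This gives
\[
\dot u_i\le\sum_{j\ne i}(c_{ij}-\nu p_{ij})(u_j-u_i)-\nu u_i.
\]
The midpoint $\bar x_i=(x_i+\tilde x_i)/2$ has drift $\sum_jc_{ij}(\bar x_i-\bar x_j)+O(m^{-3})$.

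For $d\in\{m^3,m^6\}$, let $\chi$ be a rescaled cutoff, equal to one on $[-d,d]$ and zero outside $[-2d,2d]$. Write $\chi_i=\chi(\bar x_i)$, and similarly $\chi_i'$ and $\chi_i''$. Put $S_d=\sum_i\chi_iu_i$. By It\^o's formula and the symmetry of the rates,
\begin{gather*}
dS_d\le\Big(-\nu S_d+\sum_iu_i\mathcal E_i\Big)ds+d\mathcal M,\\
\mathcal E_i=\sum_{j\ne i}c_{ij}\big[\chi_j-\chi_i-\chi_i'(\bar x_j-\bar x_i)\big]-\nu\sum_jp_{ij}(\chi_j-\chi_i)+\chi_i''+O(m^{-3})\chi_i'.
\end{gather*}
The martingale $\mathcal M$ has bracket at most $Q/d$ per unit time.

Pairs with $|i-j|>4Q$ contribute at most $Q/d$ to $|\mathcal E_i|$. A closer pair contributes at most $Qd^{-2}(|x_i-x_j|^{-1}+|\tilde x_i-\tilde x_j|^{-1})$, by Taylor's formula. Bound these inverse distances by the sum of all inverse gaps with index at most $3d$ in absolute value. By \eqref{Eq.Gaps}, we get $\max_i|\mathcal E_i|\le\Xi(s)/d$, where $\int_s^{s+1}\Xi\le Q$. For $|i|\ge3d$ we also have $|\mathcal E_i|\le Qd/i^2$.

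Take first $d=m^6$. Then $\sum u_i|\mathcal E_i|\le Q(1+\Xi)$, and Gronwall's inequality gives $S_{m^6}\le Qm$ for $s\ge-2m^2$. Take next $d=m^3$. Then
\[
\sum_iu_i|\mathcal E_i|\le\Xi\,m^{-3}S_{m^6}+Qm^{-3}\le Q(1+\Xi)m^{-2},
\]
and the martingale contributes at most $Q(m/d)^{1/2}$. Hence $S_{m^3}\le Q/m$ for $s\ge-m^2$.

The same argument applies to $-v$. So $|v_i-a|\le2m^{-1/2}$ for $|i|\le m^2$ and $s\ge-m^2$. Together with \eqref{Eq.Poisson} and \eqref{Eq.Flat}, this proves (a). It also proves (b), since the interpolation that defines $\phi$ is odd under the reflection.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop.Decomp}}
Step 1 constructs $\Phi$ and $\xi$, and Step 2 checks that $\xi$ is admissible.

\step1 Since $|\hat\vartheta|\le1$, we can write $W=\vartheta*W'+V$. Here $W'$ is an odd white noise, and $V$ is an independent odd Gaussian noise whose covariance operator is $f\mapsto f-\vartheta*\vartheta*f$. In particular $V$ has range $2\rho_0$. Put $\Phi=\Phi[W']$.

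Let $k_z^0$ be $k_z$ multiplied by a smooth radial cutoff of radius $\rho/10$ about $z$. The differences
\[
\ang{\vartheta*W',k_z}-\vartheta*\Phi(z)\qquad\text{and}\qquad\ang{V,k_z-k_z^0}
\]
have standard deviations $O(w/\rho_0)$ and $O(\rho_0/\rho)$. The first bound follows by Fourier transform. The second holds because a translation by $2\rho_0$ changes $k_z-k_z^0$ by $O(\rho_0/\rho)$ in $L^2$. By Lemma~\ref{Lem.Gauss}, uniformly in $z$,
\begin{equation}\label{Eq.Split}
\sqrt\pi\phi=\vartheta*\Phi+\ang{V,k_z^0}+\sqrt\pi F[W]+o(1).
\end{equation}

It remains to remove the dependence of $F[W]$ on $W'$. For each $e\in n^{-1}\Z^2$ near $U$, take new independent white noises $W_e',W_e''$. Let $\widetilde W_e$ and $W_e$ both equal $W_e''$ outside $B(e,\ell)$. Inside this ball, let $\widetilde W_e=W$ and $W_e=\vartheta*W_e'+V$. Both are white noises.

Their difference is a function, bounded w.o.p.\ by $Q/\rho_0$. It changes the drifts in \eqref{Eq.DBM} by at most $Q/(n\rho_0)$, during a time $2\ell$. By the maximum principle, the two solutions stay within $Qm^{-30}/n$ of each other. With \eqref{Eq.Poisson} and Lemma~\ref{Lem.Local}(a), this gives $F[W]=F[W_e]+o(1)$ on $B(e,2/n)$, simultaneously for all $e$. Take a partition of unity $\chi_e$ subordinate to these balls, and set
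\[
\xi(z)=\ang{V,k_z^0}+\sqrt\pi\sum_e\chi_e(z)F[W_e](z).
\]
Then $\xi$ is independent of $\Phi$ and satisfies (N1). By \eqref{Eq.Split}, $\psi^*=\vartheta*\Phi+\xi+o(1)$.

Against a smooth test function, $H_T$ may be replaced by $H^w$, by \eqref{Eq.Rigid}. Also $\ang{W,k_z}-\Phi$ tends to $0$ in $L^2$ when paired with such a function. Lemma~\ref{Lem.Gauss} now gives the convergence of the pairings.

\step2 For (N2), the Gaussian term has variance $O(\log m)$, so its supremum is $O((\log n)^{3/4})$. Up to $O(1)$, $|F|$ is bounded by the largest oscillation of $h_X-\bar h$ over a nearby interval of length $m^2/n$. Let $I$ be the corresponding interval for the Airy point process. The number of points in $I$ has variance $\int_I\int_{I^c}K_{\mathrm{Ai}}^2=O(\log m)$. This follows from the formula for the Airy kernel, which gives $|K_{\mathrm{Ai}}(x,x')|\le C\min(T^{1/2},|x-x'|^{-1})$ for $-x\asymp-x'\asymp T$, and a contribution $O(1)$ from the other $x'$. The same bound holds for $X$ when $N$ is large. By Bennett's inequality, a deviation of $\e\log n$ has probability at most
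\[
2\Big(\frac{C\log m}{\e\log n}\Big)^{\e\log n},
\]
which is smaller than every power of $n$. A union bound over a grid, as for \eqref{Eq.Rigid}, proves (N2).

For (N3), choose $y_{k_*}$ within $O(1/n)$ of $\Im z$, and let $\sigma$ be the reflection in the nearest lattice line. By Gaussian regression, $V=W-\vartheta*\vartheta*W+V_0$, where $V_0$ is independent of $W$. Near $z$, the law of $V_0$ is invariant under $V_0\mapsto-V_0\circ\sigma$. We have
\[
\xi(z)=\sqrt\pi F[W](z)+\ang{W,k_z^0-\vartheta*\vartheta*k_z^0}+\ang{V_0,k_z^0}+o(1).
\]
Replace $(W,V_0)$ by $(W^\varsigma,-V_0\circ\sigma)$, which preserves the law near $z$. We claim that each term turns into minus its reflection, up to $o(1)$. For the third term this is exact. For the second, the kernel is even in $y$, its $y$-derivative has $L^2$ norm $O(1/w)$, and $|\varsigma-\sigma|=O(\mesh)=O(w/m^2)$. For the first, use Lemma~\ref{Lem.Local}(b) and the fact that $F$ is $Qn$-Lipschitz in $y$. This proves (N3). \qed

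\section{Proof of Theorem~\ref{Thm.Main}}\label{Sec.Proof}

Step 1 sets up the coupling. Step 2 proves (a) and (c), and Step 3 proves (b). We treat positive islands. The negative ones follow by applying the same argument to $(-G,-\xi)$.

\step1 Fix $\K$, $\e$, and finitely many embeddings and test functions. Choose a rectangle $U$ containing all of them, so large that the clusters meeting a neighborhood of $\K$ are likely to lie in $U$. Apply Proposition~\ref{Prop.Decomp}.

Let $D=(-L,L)\times(0,2L)$. By the Markov property and the Cameron--Martin formula, the laws of $\Phi$ and $\Phi_D$ near $\overline U$ are close in total variation when $L$ is large. We couple the two fields, independently of $\xi$, to agree there with probability close to one. Also, $\Phi_D$ is the pullback of a GFF on $\HH$ by a conformal map that tends to the identity on $U$ as $L\to\infty$. It therefore suffices to prove the assertions for the clusters of $\Phi_D$, on the event of agreement. A diagonal argument, with a countable dense family of embeddings and test functions, then gives the theorem.

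Let the vertex values of $G$ be the orthogonal projection of $\Phi_D$ onto the functions that are affine on each triangle of the square lattice with parallel diagonals. This is a discrete GFF \cite{SS}. Add independent bridges on the edges. By the standard finite element estimate, the projection changes $\vartheta*\Phi_D(z)$ by a Gaussian variable of standard deviation $O(\mesh/\rho_0)$. Replacing the convolution by a sum over vertices costs $O(Q\mesh/\rho_0)$. Hence the field $\psi$ of Definition~\ref{Def.Noise} satisfies $\sup_U|\psi-\psi^*|\to0$. Up to the displacement $\mathsf p$, the positive islands are the components of $\{\psi^*>\lambda\}$.

\step2 Apply Proposition~\ref{Prop.Compare} to $(G,\xi)$ with $u=\lambda$, and to $(-G,-\xi)$ with $u=-\lambda$. For paths of any fixed diameter, it gives
\begin{align}
&\text{paths in }\{\psi^*\ge\lambda-o(1)\}\text{ are within $o(1)$ of paths in }\{G>0\},\label{Eq.Up}\\
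&\text{paths in }\{\psi^*\le\lambda+o(1)\}\text{ are within $o(1)$ of paths in }\{G<2\lambda\}.\label{Eq.Down}
\end{align}
By continuity of $\psi^*$, the same holds for continua, in the Hausdorff metric.

By \eqref{Eq.Up} and (F1), islands that come near $\K$ stay in $U$. Applying \eqref{Eq.Up} to a path that visits a fine net of such an island proves (a). The first half of (c) follows in the same way.

Now suppose a positive cluster crosses $\Theta_h$ horizontally. By gluing, $\{G>0\}$ crosses a slightly shorter and wider rectangle. If no positive island crosses $\Theta_\square$ horizontally, then $\{\psi^*\le\lambda\}$ crosses it vertically, up to an $o(1)$ displacement. By \eqref{Eq.Down}, the sets $\{G>0\}$ and $\{G<2\lambda\}$ form a cross in a fixed embedding. Lemma~\ref{Lem.NoCross}(b) excludes this, which completes (c).

\step3 Every simple arc is the axis of an arbitrarily thin rectangle. So (c), applied to countably many embeddings, shows that a simple arc in a positive cluster is approximated by paths in positive islands. Similarly, \eqref{Eq.Down} and Lemma~\ref{Lem.NoCross}(a) show that every annular neighborhood of a circuit in a positive cluster contains a separating circuit in a positive island. Both statements hold with probability tending to one.

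Let $\Cl$ be one of the finitely many positive clusters in (b), and let $\e'>0$. A Brownian path surrounds its starting point at arbitrarily small scales. By the loop soup description, $\Cl$ thus contains a point $w_0$ and a circuit of diameter less than $\e'/2$ around it. Moreover, a dense set of points of $\Cl$ is joined to $w_0$ by arcs in $\Cl$. Let $I$ be an island containing a circuit close to this one. Take a fine finite net of such points outside the circuit. The island paths that approximate their arcs must cross the circuit in $I$, so they belong to $I$. With (a) and the disjointness of the clusters, this shows that $I$ is within Hausdorff distance $\e'$ of $\Cl$.

Finally, let $\Cl$ be outermost, with outer boundary $\Gamma$. By (F3), $\Cl\cap\FPS^{2\lambda}=\Gamma$. The shore of $I$ is a continuum on which $\psi^*=\lambda$, and it comes within $2\e'$ of a rightmost point of $\Gamma$. By \eqref{Eq.Down} it is shadowed by a path in $\{G<2\lambda\}$. For small $\e'$, Lemma~\ref{Lem.Glue}(a) attaches this path to $\FPS_\mesh^{2\lambda}$, with probability close to one. The shore is then within $o(1)$ of $\FPS^{2\lambda}$ and within $\e'$ of $\Cl$. By compactness, it lies within $\e$ of $\Gamma$ when $\e'$ is small.

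Conversely, for small $\e'$, each point of $\Gamma$ is within $\e$ both of $I$ and of the unbounded component of the complement of $\overline I$. It is therefore within $\e$ of the shore. This proves (b). \qed

\end{document}
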